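# The no-slip paradox for the thin-film equation: the support is constant for every $n\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $n\ge3$ the support of every weak solution of $u_t+(u^nu_{xxx})_x=0$ with locally finite dissipation is independent of time. This was known for $n\ge4$ and conjectured for $3\le n<4$, a range containing the physical no-slip case $n=3$. The theorem is local and assumes nothing about the contact angle or the free boundary. It also covers radial solutions in every dimension, drops driven by gravity, and limits of vanishing slip.

## 1. Introduction

The thin-film equation
$$u_t+(u^nu_{xxx})_x=0,\qquad u\ge0, \tag{1}$$
describes the height of a viscous film driven by surface tension. The exponent $n=3$ corresponds to the no-slip condition at the substrate, and $n<3$ to models with slip. Huh and Scriven [12] observed that without slip a moving wedge of fluid dissipates energy at an infinite rate. For (1), this *no-slip paradox* is the conjecture that **for $n\ge3$ the support of a solution is constant in time**. See [9, §1.1], and [13, 19] for recent discussions.

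### Previous results

Bernis and Friedman [4] constructed nonnegative weak solutions. The best unconditional result on the conjecture that I know is that of Beretta, Bertsch and Dal Passo [1] from 1995: the support is constant if $n\ge4$. They also showed that the support of the solutions they construct cannot shrink if $n\ge3/2$. For $n<3$ supports can expand, and those of strong solutions do so at finite speed [2].

For $3\le n<4$ there are the following partial results.

* There are no self-similar source-type solutions (Bernis, Peletier and Williams [5]).
* When a small slip term is added to the mobility $u^3$, spreading is logarithmically slow in the slip length (Giacomelli and Otto [10]; see also Delgadino and Mellet [8]).
* Knüpfer and Velázquez [13] and Taranets and Chugunova [18] obtain pinning, or infinite dissipation at a moving contact point, under assumptions on the shape of the solution near that point.

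A weak solution need not satisfy such assumptions. Its edge could oscillate, emit a precursor film, or consist of infinitely many steep droplets.

### New results

Let $I\subset\mathbb R$ be an open interval and $0<T<\infty$. For a nonnegative $u\in C([0,T]\times I)$ write
$$P=\{(t,x)\in(0,T)\times I:\ u(t,x)>0\}.$$
Supports are taken relative to $I$. We call $u$ a *weak solution with locally finite dissipation* if:

* $u_{xxx}\in L^2_{\rm loc}(P)$;
* $u^nu_{xxx}^2$ is integrable over $P\cap\{x\in I'\}$ for each compact $I'\subset I$;
* $u_t+(\mathbf 1_Pu^nu_{xxx})_x=0$ in distributions.

The standard solutions [1, 4], which exist for all nonnegative $H^1$ data, belong to this class by the energy inequality.

**Theorem 1.** *Let $n\ge3$. Every weak solution of (1) with locally finite dissipation satisfies*
$$\operatorname{supp}u(t,\cdot)=\operatorname{supp}u(0,\cdot)\qquad\text{for all }t\in[0,T].$$

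Neither hypothesis can be dropped. With $p=3/n$ and $c=p(p-1)(2-p)$, the function $(ct-x)_+^p$ solves (1) in distributions, with dissipation density $c^2(ct-x)^{2p-3}$ on $P$. For $3/2<n<3$ it advances with locally finite dissipation. For $n>3$ it recedes with infinite dissipation.

Theorem 1 is the case $\omega=1$, $J=\mathbf 1_Pu^nu_{xxx}$ of the following statement, in which no law relates the flux to the height.

**Theorem 2.** *Let $n\ge3$ and let $\omega\in C^1(I)$ be positive. Let $0\le u\in C([0,T]\times I)$ with $u_{xxx}\in L^2_{\rm loc}(P)$, and let $J$ be a measurable function vanishing outside $P$. Suppose that*
$$\iint_{P\cap\{x\in I'\}}\Big(u^nu_{xxx}^2+\frac{J^2}{u^n}\Big)\,dx\,dt<\infty\quad\text{for every compact }I'\subset I, \tag{2}$$
*and that $\omega u_t+J_x=0$ in distributions. Then $\operatorname{supp}u(t,\cdot)$ is independent of $t\in[0,T]$.*

Section 4 deduces the conjecture for radial solutions in all dimensions, along with other consequences. Non-radial solutions in dimension two and higher are not treated. The theorems concern the support rather than the set $\{u>0\}$, since an isolated zero can lift off [7].

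### Method

Lemma 3 below resembles an estimate in the treatment of fourth-order equations as transport gradient flows by Loibl, Matthes and Zinsl [15]. Building on the flow interchange technique of Matthes, McCann and Savaré [16], they gain second-order estimates by differentiating the energy along an auxiliary heat flow, integrating by parts and completing squares.

For (1), the heat flow corresponds to the entropy $\int u^{2-n}$, which is infinite when there is a dry region. Our estimate can be read in terms of the one-sided flow $\partial_su=u^{n-1}(u_{xx})_+^2$, which only fills valleys. It formally dissipates the energy $\frac12\int u_x^2$ at the rate
$$\int u^{n-1}(u_{xx})_+^3 .$$
Lemma 3 bounds this rate by the thin-film dissipation. It is a one-sided form of an inequality of Bernis [3] (see also [11]) that remains valid for $n\ge3$ and for nonzero contact angles. The equation enters only through the two terms in (2), which are the squared slope and the squared speed of a curve in the transport geometry with mobility $u^n$ (compare [14]).

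We then follow the fluid with an auxiliary functional that penalizes position, transported mass and height together. Every increase of this functional costs either time or dissipation at small heights, and the total available is too small for a dry interval to be wetted.

## 2. Three lemmas

Throughout, $n\ge3$, and $C$ denotes constants depending only on $n$.

**Lemma 3 (one-sided estimate).** *Let $0\le f\in C(I)$ be locally $H^3$ on $\{f>0\}$, and let $0\le\zeta\in C_c^1(I)$. Then*
$$\int_{\{f>0\}}\zeta^6f^{n-1}(f'')_+^3\le2\int_{\{f>0\}}\zeta^6f^n(f''')^2+864\int_I|\zeta'|^6f^{n+2}.$$

*Proof.* Work on a component $(\alpha,\beta)$ of $\{f>0\}$. Set
$$w=(f'')_+,\qquad X=\zeta^3f^{(n-2)/2}f'w,\qquad Y=\zeta^6f^{n-1}f'w^2.$$
Since $n-1\ge2$, completing two squares gives
$$\begin{aligned}
Y'&=\zeta^6f^{n-1}w^3+(n-1)X^2+2X\zeta^3f^{n/2}f'''+6X\zeta^2\zeta'f^{n/2}w\\
&\ge\zeta^6f^{n-1}w^3-\zeta^6f^n(f''')^2-9\zeta^4|\zeta'|^2f^nw^2\\
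&\ge\tfrac12\zeta^6f^{n-1}w^3-\zeta^6f^n(f''')^2-432|\zeta'|^6f^{n+2}.
\end{aligned}$$
The last step uses $9p^2q\le\frac12p^3+432q^3$ with $p=\zeta^2w$ and $q=|\zeta'|^2f$.

There are points $\beta_i\uparrow\beta$ with $Y(\beta_i)\le0$. Indeed, if $\beta\in I$, then $f(\beta)=0$, so $f'<0$ at points arbitrarily close to $\beta$. Otherwise $\zeta$ vanishes near $\beta$. Likewise there are $\alpha_i\downarrow\alpha$ with $Y(\alpha_i)\ge0$. Integrate over $(\alpha_i,\beta_i)$, let $i\to\infty$, and sum over the components. ∎

Next consider the classical quantity
$$\Theta[f]=(f')^2-2ff'',\qquad \Theta[f]'=-2ff'''.$$
On a parabolic droplet it equals the squared slope at the edge. The next lemma bounds it, with a logarithmic loss, on any interval where the film stays above a given height. A slope bound in a similar spirit, for the equation with slip, appears in [8].

**Lemma 4.** *Let $B$ be a compact interval, and let $f\in H^3(B)$ satisfy $0<m\le f\le1$. Put $D=\int_Bf^n(f''')^2$. Then*
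$$\max_B\Theta[f]\le\max\Big\{\frac{32}{|B|^2},\ \Big(46\,m^{3-n}D\log\frac4m\Big)^{2/5}\Big\}.$$

*Proof.* Write $\Theta=\Theta[f]$ and assume $\Theta_0=\max\Theta>0$. Let $B'$ be a component of $\{\Theta\ge\Theta_0/2\}$ containing a maximum point of $\Theta$, and let $H=\max_{B'}f$. We have
$$(\sqrt f)''=-\frac{\Theta}{4f^{3/2}},\qquad\Big(\frac{(f')^2}{f}\Big)'=\Theta\,\Big(\frac1f\Big)'.$$
By the first identity, $\sqrt f$ is strictly concave on $B'$. So $f$ is strictly monotone on each side of its maximum point in $B'$. Integrating the second identity from that point gives
$$(f')^2\ge\frac{\Theta_0}{2}\Big(1-\frac fH\Big)\quad\text{on }B'.$$
Substituting $z=f/H$ on the at most two monotone pieces yields
$$|B'|\le2H\sqrt{\frac2{\Theta_0}}\int_0^1\frac{dz}{\sqrt{1-z}}\le\sqrt{\frac{32}{\Theta_0}}$$
and
$$\int_{B'}\frac{dx}f\le2\sqrt{\frac2{\Theta_0}}\int_m^1\frac{dz}{z\sqrt{1-z}}\le\sqrt{\frac8{\Theta_0}}\,\log\frac4m .$$
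If $B'=B$, the first bound proves the claim. Otherwise $\Theta=\Theta_0/2$ at an endpoint of $B'$, so
$$\frac{\Theta_0}2\le2\int_{B'}f|f'''|\le2D^{1/2}\Big(m^{3-n}\int_{B'}\frac{dx}f\Big)^{1/2}.$$
The second bound then gives $\Theta_0^{5/2}\le16\sqrt8\,m^{3-n}D\log(4/m)$, and $16\sqrt8<46$. ∎

The last lemma is a linear trace estimate. Its constant does not depend on the length of the time interval.

**Lemma 5.** *There is an absolute constant $C_0$ with the following property. Let $S\ge1$, and let $\omega\in C^1([-1,1])$ satisfy $1\le\omega\le2$ and $|\omega'|\le1$. Suppose that $v\in C([0,S]\times[-1,1])$, that $v_{yyy},j\in L^2$, and that $\omega v_\tau+j_y=0$ in distributions. Then, for all $(\tau,y)$,*
$$|v(\tau,y)-v(0,y)|\le C_0\Big(\iint (v_{yyy}^2+j^2)\Big)^{1/2}+C_0\iint|j|.$$

*Proof.* By reflection assume $y\le0$. Fix $\rho\in C_c^\infty(0,1)$ with integral $1$ and vanishing first and second moments. For $0<\kappa\le1$ set
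$$\rho_\kappa(z)=\kappa^{-1}\rho\Big(\frac{z-y}{\kappa}\Big),\qquad A_\kappa(\tau)=\int\rho_\kappa(z) v(\tau,z)\,dz.$$
Then $A_\kappa$ is absolutely continuous, with $A_\kappa'=\int(\rho_\kappa/\omega)'j\,dz$. This formula and Taylor's formula give, for a.e. $\tau$,
$$|A_\kappa'(\tau)|\le C\kappa^{-3/2}\|j(\tau)\|_{L^2},\qquad|A_\kappa(\tau)-v(\tau,y)|\le C\kappa^{5/2}\|v_{yyy}(\tau)\|_{L^2}.$$
Hence $e_\kappa=A_\kappa-A_{\kappa/2}$ satisfies
$$\sup_\tau e_\kappa^2\le\frac1S\int_0^Se_\kappa^2+2\int_0^S|e_\kappa e_\kappa'|\le C\kappa\iint(v_{yyy}^2+j^2).$$
By continuity, $A_\kappa(\tau)\to v(\tau,y)$ as $\kappa\to0$ for every $\tau$. Summing over $\kappa=1,\frac12,\frac14,\dots$ therefore gives
$$|v(\tau,y)-A_1(\tau)|\le C\Big(\iint(v_{yyy}^2+j^2)\Big)^{1/2}\qquad\text{for all }\tau\in[0,S].$$
Finally, $|A_1(\tau)-A_1(0)|\le C\iint|j|$. All the constants here are absolute. ∎

## 3. Proof of Theorem 2

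### 3.1. Reductions

The hypotheses are preserved by restriction to a shorter time interval, and by time reversal with $J$ replaced by $-J$. It therefore suffices to prove the following: if $u(0,\cdot)$ vanishes near $x_0\in I$, then $u(t,\cdot)$ vanishes near $x_0$ for every $t$.

For a.e. $t$, the function $u(t,\cdot)$ is locally $H^3$ on its positivity set. By (2) and Lemma 3, the measure
$$d\mu=\mathbf 1_P\Big(u^nu_{xxx}^2+\frac{J^2}{u^n}+u^{n-1}(u_{xx})_+^3\Big)\,dx\,dt$$
is finite on $[0,T]\times I'$ for each compact $I'\subset I$.

Shrink $I$ around $x_0$, and multiply $\omega$ and $J$ by a constant. We may then assume that $u$ is bounded and uniformly continuous, that $\mu$ has finite total mass $\|\mu\|$, and that
$$u(0,\cdot)=0\ \text{ on } I,\qquad |I|\le1,\qquad1\le\omega\le2,\qquad|I|\sup|\omega'|\le1.$$
In particular $J\in L^2$. We shall prove that $u\equiv0$.

Fix $\chi\in C_c^\infty(I)$ with integral $1$, and define
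$$M(t,x)=\int_I\chi(y)\int_x^y\omega(z)u(t,z)\,dz\,dy+\int_0^t\!\!\int_I\chi J.$$
Then $M$ is continuous, $M(0,\cdot)=0$, and $M_x=-\omega u\le0$. The continuity equation gives $M_t=J$ in distributions. Thus $M(t,x)$ is the net mass that has crossed $x$ to the right. For a.e. $x$ we have $J(\cdot,x)\in L^1(0,T)$ and
$$M(t,x)=\int_0^tJ(\tau,x)\,d\tau\quad\text{for all }t\in[0,T]. \tag{3}$$

Fix two such points $a<b$. Fix $\delta>0$ so small that
$$I_a=[a-4\delta,a+4\delta],\qquad I_b=[b-4\delta,b+4\delta]$$
are disjoint subsets of $I$. Put $\sigma_a=1$ and $\sigma_b=-1$. For $c\in\{a,b\}$ and positive parameters $K,\lambda,\eta$, define
$$F_c(t,x)=|x-c|+\frac{\sigma_cM(t,x)}\lambda+K\big(u(t,x)-\eta\big)_+,\qquad\Psi_c(t)=\min_{x\in I_c}F_c(t,x).$$
The functions $\Psi_c$ are continuous, and $\Psi_c(0)=0$.

**Claim.** *There is $K$ such that, for every sufficiently small $\lambda$, there is $\eta$ for which $\Psi_a<\delta$ and $\Psi_b<\delta$ on $[0,T]$.*

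The Claim implies the theorem. For each $t$ it provides $x\in I_a$ and $y\in I_b$ with $M(t,x)\le\lambda\delta$ and $M(t,y)\ge-\lambda\delta$. Hence
$$\int_{a+4\delta}^{b-4\delta}u(t,z)\,dz\le M(t,x)-M(t,y)\le2\lambda\delta.$$
Let $\lambda\to0$, then $\delta\to0$, and finally let $a$ and $b$ tend to the endpoints of $I$.

### 3.2. Choice of parameters

Let $C_1$ be the constant in Lemma 7 below, which depends only on $n$. We choose the parameters in the following order.

**The weight $K$.** Choose $K\ge1$ with
$$10^8K^{-3}T\le\delta/16. \tag{4}$$

**The height $\lambda$.** Since $\mu$ is finite and carried by $\{u>0\}$, every sufficiently small $\lambda\in(0,1)$ satisfies
$$K\lambda\le\delta/4,\qquad C_1K^2\mu(\{u\le2\lambda\})\le\delta/16. \tag{5}$$
Fix any such $\lambda$.

**The set $U$ and the length $r$.** For $c\in\{a,b\}$, (3) shows that $M(\cdot,c)$ is absolutely continuous, with zero derivative a.e. on $\{t:u(t,c)=0\}$. Therefore
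$$Z=\{\sigma_cM(t,c)/\lambda:\ c\in\{a,b\},\ t\in[0,T],\ u(t,c)=0\}$$
has Lebesgue measure zero. Choose an open set $U\supset Z$ with $|U|\le\delta/4$. By uniform continuity and compactness, there is $r\in(0,\delta)$ such that
$$|u(t,x)-u(t,y)|\le\lambda/8\quad\text{whenever }|x-y|\le r, \tag{6}$$
and such that, for $c\in\{a,b\}$,
$$|x-c|+\frac{\sigma_cM(t,x)}\lambda+Kz\in U\quad\text{whenever }|x-c|\le r,\ \ u(t,x)\le r,\ \ 0\le z\le r. \tag{7}$$

**The floor $\eta$.** Put
$$D(t)=\int_{\{u(t,\cdot)>0\}}u^nu_{xxx}^2\,dx,\qquad W(t)=r^{-3}+D(t)\log(8/\eta).$$
Then $\int_0^TW\le Tr^{-3}+\|\mu\|\log(8/\eta)$. The sets $\{\frac128^{-k}\le u\le3\cdot8^{-k}\}$, $k\in\mathbb N$, are disjoint. Their $\mu$-measures $\mu_k$ are thus summable, so $\liminf_k k\mu_k=0$. Hence we can choose $\eta=8^{-k}$ with
$$\eta\le\min\Big\{\frac r2,\frac\lambda{24}\Big\},\qquad C_1K^2\,\mu(\{\eta/2\le u\le3\eta\})\int_0^TW\,dt\le\Big(\frac\delta{16}\Big)^2. \tag{8}$$

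### 3.3. Touching points

Suppose the conclusion of the Claim fails for these parameters. Let $T_*$ be the first time at which $\max\{\Psi_a,\Psi_b\}=\delta$. Reflection in $x$ changes the signs of $J$ and $M$ and exchanges the roles of $a$ and $b$, so we may assume $\Psi_a(T_*)=\delta$. Write $F=F_a$ and $\Psi=\Psi_a$.

Since $\Psi_b\le\delta$ on $[0,T_*]$ and $M$ is nonincreasing in $x$,
$$M\ge-\lambda\delta\quad\text{on }[0,T_*]\times I_a. \tag{9}$$

The set $G=[0,\delta/2]\setminus U$ is compact, and $|G|\ge\delta/4$. For $s\in G$, let $t_s$ be the **last** time in $[0,T_*]$ at which $\Psi\le s$. Then $t_s<T_*$ and $\Psi(t_s)=s$. Choose a minimizer $x_s$ of $F(t_s,\cdot)$ on $I_a$, and put $h_s=u(t_s,x_s)$. By construction,
$$F(t,x)\ge s=F(t_s,x_s)\quad\text{for all }(t,x)\in[t_s,T_*]\times I_a. \tag{10}$$

**Lemma 6.** *For $s\in G$ we have $|x_s-a|\le2\delta$ and $\eta\le h_s\le\lambda$. If $h_s\le2\eta$, then $|x_s-a|>r$.*

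*Proof.* By (9), $|x_s-a|\le s+\delta\le2\delta$. Also $M(t_s,x_s)\le\lambda s$, so
$$\int_{x_s}^{a+4\delta}u(t_s,x)\,dx\le\lambda(s+\delta)<2\delta\lambda.$$
The interval of integration has length at least $2\delta$, so it contains a point where $u(t_s,\cdot)<\lambda$.

Suppose $h_s>\lambda$, and let $y$ be the first point to the right of $x_s$ with $u(t_s,y)=\lambda$. On $[x_s,y]$ we have $\omega u\ge\lambda$, so $|x-a|+M/\lambda$ is nonincreasing there. The last term of $F$ is strictly smaller at $y$ than at $x_s$. This contradicts minimality, so $h_s\le\lambda$.

If $h_s\le2\eta$ and $|x_s-a|\le r$, then (7) gives $s\in U$, which is false.

Finally, suppose $h_s<\eta$. Then $x_s\ne a$, by what was just proved. Near $x_s$ we have $F(t_s,\cdot)=|x-a|+M/\lambda$, with $|M_x|/\lambda\le2\eta/\lambda<1$. Moving towards $a$ decreases $F$, again a contradiction. ∎

### 3.4. The cost of one step

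**Lemma 7.** *There is $C_1=C_1(n)$ with the following property. Let $s\in G$ and $h=h_s$. There are a time $t_s'\in(t_s,T_*)$ and a rectangle $Q_s=[t_s,t_s']\times B$, with $B\subset I_a$, such that*
$$h/2\le u\le3h/2\ \text{ on }Q_s,\qquad\Psi(t_s')\le s+Kh,$$
*and at least one of the following holds:*

1. $Kh\le10^8K^{-3}(t_s'-t_s)$;
2. $Kh\le C_1K^2\mu(Q_s)$;
3. $h\le2\eta$ *and* $h^2\le C_1\,\mu(Q_s)\int_{t_s}^{t_s'}W\,dt$.

*Proof.* Put $\varepsilon=\min\{10^{-4},1/(200C_0)\}$.

**Step 1: the rectangle.** For $\ell>0$ let
$$R_\ell=\big[t_s,\min\{t_s+\ell^4h^{-n},T_*\}\big]\times[x_s-\ell,x_s+\ell].$$
Let $\ell$ be the largest number in $(0,Kh/100]$ such that $|u-h|\le h/4$ on $R_\ell$. It exists by continuity. Put $B=[x_s-\ell,x_s+\ell]$. All the spatial intervals considered here lie in $I_a$, by (5) and Lemma 6.

Let $t_s'$ be the largest time in $(t_s,T_*]$ for which $Q_s=[t_s,t_s']\times B$ satisfies
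$$\max_{Q_s}|u-h|\le\frac h2,\qquad\iint_{Q_s}|J|\le\varepsilon h\ell^2. \tag{11}$$

For $t\in[t_s,t_s']$, consider $M(t,\cdot)-M(t_s,\cdot)$ on $B$. By (3), its mean has modulus at most $\varepsilon h\ell/2$. Its derivative has modulus at most $2(h/2+h/4)=3h/2$. Consequently
$$|M(t,x_s)-M(t_s,x_s)|\le\frac{\varepsilon h\ell}2+\frac{3h\ell}4\le h\ell. \tag{12}$$
Since $h\le\lambda$ and $\ell\le Kh/100$, it follows that
$$\Psi(t_s')\le F(t_s',x_s)\le s+\frac{h\ell}\lambda+\frac{Kh}2\le s+Kh\le\frac{3\delta}4.$$
Hence $t_s'<T_*$. By maximality, **one of the two inequalities in (11) is an equality**.

**Step 2: rescaling.** Let $S=(t_s'-t_s)h^n\ell^{-4}$. On $[0,S]\times[-1,1]$ define
$$v(\tau,y)=\frac{u(t,x)}h,\qquad j(\tau,y)=\frac{\ell^3J(t,x)}{h^{n+1}},\qquad\text{where } t=t_s+\frac{\ell^4\tau}{h^n},\quad x=x_s+\ell y.$$
Then $\omega(x_s+\ell y)v_\tau+j_y=0$, and this weight satisfies the hypotheses of Lemma 5. We have $v(0,0)=1$ and $|v(0,\cdot)-1|\le\frac14$. The conditions (11) become $\max|v-1|\le\frac12$ and $\iint|j|\le\varepsilon$.

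The three terms of $\mu$ scale in the same way, which gives
$$E:=\iint\big(v_{yyy}^2+j^2+(v_{yy})_+^3\big)\,dy\,d\tau\le2^n\frac{\ell}{h^2}\,\mu(Q_s). \tag{13}$$
If $E>\varepsilon^2/4$, then alternative 2 follows from (13) and $\ell\le Kh$. From now on assume $E\le\varepsilon^2/4$.

If $S<1$, then $Q_s\subset R_\ell$, so $|v-1|\le\frac14$. Also $\iint|j|\le(2E)^{1/2}<\varepsilon$. Both inequalities in (11) would then be strict. Therefore $S\ge1$, and $R_\ell\subset Q_s$.

Lemma 5 now gives
$$|v(\tau,y)-v(0,y)|\le0.01\quad\text{on }[0,S]\times[-1,1]. \tag{14}$$
In particular $\max|v-1|<\frac12$, so $\iint|j|=\varepsilon$. By the Cauchy–Schwarz inequality,
$$\varepsilon^2\le2SE. \tag{15}$$

If $\ell=Kh/100$, then $S\ge1$, $h\le1$ and $n\ge3$ give
$$t_s'-t_s\ge10^{-8}K^4h^{4-n}\ge10^{-8}K^4h,$$
which is alternative 1. So assume $\ell<Kh/100$. By the maximality of $\ell$, there is $(\tau_0,y_0)\in[0,1]\times[-1,1]$ with
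$$|v(\tau_0,y_0)-1|=\tfrac14. \tag{16}$$

Let $\Gamma$ be the set of $\tau\in(0,S)$ for which $v(\tau,\cdot)\in H^3(-1,1)$ and
$$\int_{-1}^1(v_{yy})_+\,dy\le\frac1{150}.$$
By the inequalities of Hölder and Chebyshev, its complement in $(0,S)$ has measure at most $4\cdot150^3E\le\frac12$. Thus $|\Gamma|\ge S/2$.

**Step 3: the remaining case forces $h\le2\eta$.** Suppose $h>2\eta$. Then $u(t_s,\cdot)\ge3h/4>\eta$ on $B$. Also $|M_x(t_s,\cdot)|\le5h/2\le5\lambda/2$ there. So (10) gives
$$0\le F(t_s,x)-F(t_s,x_s)\le4\ell+K\big(u(t_s,x)-h\big)\qquad\text{for }x\in B.$$
Thus $v(0,\cdot)\ge0.96$, and $v\ge0.95$ everywhere by (14). Then (16) forces $v(\tau_0,y_0)=1.25$. Using (14) again, for every $\tau$,
$$v(\tau,y_0)+v(\tau,-y_0)-2v(\tau,0)\ge1.23+0.95-2.02=0.16.$$
For $\tau\in\Gamma$, however, the left side equals $\int(|y_0|-|y|)_+v_{yy}\,dy\le1/150$. This contradiction proves $h\le2\eta$.

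**Step 4: a lower bound for $\Theta$.** By (14) and (16), $|v(\tau,y_0)-v(\tau,0)|\ge\frac15$ for all $\tau$. Moreover,
$$v_y^2=\Theta[v]+2vv_{yy}\le\Theta[v]+3(v_{yy})_+.$$
For $\tau\in\Gamma$ this gives
$$\frac1{25}\le\int_{-1}^1v_y^2\,dy\le2\max_y\Theta[v(\tau,\cdot)]+\frac1{50}.$$
In the original variables,
$$\max_B\Theta[u(t,\cdot)]\ge\frac{h^2}{100\,\ell^2} \tag{17}$$
on a subset of $[t_s,t_s']$ of measure at least $(t_s'-t_s)/2$.

**Step 5: an upper bound for $\Theta$.** By Lemma 6, $|x_s-a|>r$. Let $L$ be the closed segment of length $r$ that starts at $x_s$ and points towards $a$.

Fix $t\in[t_s,t_s']$. We have $u(t,x_s)\le3\eta\le\lambda/8$. By (6), $u(t,\cdot)\le\lambda/4$ on $L$, and so $|M_x(t,\cdot)|\le\lambda/2$ there. For $x\in L\setminus B$, (10) and (12) give
$$0\le F(t,x)-F(t_s,x_s)\le-\frac{|x-x_s|}2+\frac{h\ell}\lambda+K\big(u(t,x)-\eta\big)_+.$$
Here $h\ell/\lambda\le\ell/12<|x-x_s|/2$, which forces $u(t,x)>\eta$. On $B$ we already know that $\eta/2\le u\le3\eta$. Therefore
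$$\eta/2\le u(t,\cdot)\le1\quad\text{on the interval }B\cup L,$$
whose length is at least $r$.

Apply Lemma 4 on this interval with $m=\eta/2$. Since $h\le1$ and $h\le4m$, we have $h^{n-3}m^{3(3-n)/5}\le C$. For a.e. $t\in[t_s,t_s']$ we obtain
$$h^{n-3}\Big(\max_B\Theta[u(t,\cdot)]\Big)_+^{3/2}\le C\Big(r^{-3}+\big(D(t)\log(8/\eta)\big)^{3/5}\Big)\le CW(t).$$
Integrating in time and using (17),
$$S\ell=(t_s'-t_s)\frac{h^n}{\ell^3}\le C\int_{t_s}^{t_s'}W\,dt.$$
Finally, (15) and (13) give
$$\varepsilon^2h^2\le2^{n+1}S\ell\,\mu(Q_s)\le C\mu(Q_s)\int_{t_s}^{t_s'}W\,dt.$$
This is alternative 3. ∎

### 3.5. Summing the costs

Let $s_1=\min G$. As long as the set on the right is nonempty, define
$$s_{i+1}=\min\{s\in G:\ s\ge s_i+Kh_{s_i}\}.$$
Since $h_{s_i}\ge\eta$, the process stops after finitely many steps. The intervals $[s_i,s_i+Kh_{s_i})$ cover $G$, so
$$\sum_iKh_{s_i}\ge\frac\delta4. \tag{18}$$

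By Lemma 7, $\Psi(t'_{s_i})\le s_{i+1}$. Since $t_{s_{i+1}}$ is the last time at which $\Psi\le s_{i+1}$, we have $t'_{s_i}\le t_{s_{i+1}}$. Thus the intervals $[t_{s_i},t'_{s_i}]$ have disjoint interiors, and the rectangles $Q_{s_i}$ overlap only in $\mu$-null sets.

Assign to each index one alternative of Lemma 7 that it satisfies.

* The indices with alternative 1 contribute at most $10^8K^{-3}T\le\delta/16$ to the sum in (18), by (4).
* For alternative 2, the rectangles lie in $\{u\le2\lambda\}$. These indices contribute at most $C_1K^2\mu(\{u\le2\lambda\})\le\delta/16$, by (5).
* For alternative 3, the rectangles lie in $\{\eta/2\le u\le3\eta\}$. By the Cauchy–Schwarz inequality and (8), these indices contribute at most
$$K\Big(C_1\,\mu(\{\eta/2\le u\le3\eta\})\int_0^TW\,dt\Big)^{1/2}\le\frac\delta{16}.$$

The total is at most $3\delta/16$, contradicting (18). This proves the Claim, and with it Theorems 2 and 1. ∎

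## 4. Consequences

Throughout this section, $n\ge3$.

**Corollary 8 (radial solutions).** *Let $d\ge2$, and let $\Omega$ be $\mathbb R^d$ or an open ball centred at the origin. Let $0\le u\in C([0,T]\times\Omega)$ be radial, and let $P$ be its positivity set in $(0,T)\times\Omega$. Assume that $\nabla\Delta u\in L^2_{\rm loc}(P)$, that $u^n|\nabla\Delta u|^2$ is integrable over $P\cap\{x\in\Omega'\}$ for each compact $\Omega'\subset\Omega$, and that*
$$u_t+\nabla\cdot(\mathbf 1_Pu^n\nabla\Delta u)=0$$
*in distributions. Then $\operatorname{supp}u(t,\cdot)$ is independent of $t$.*

*Proof.* Write $\varrho=|x|>0$ and $q(\xi)=\xi(\xi-2)(\xi+d-2)$. On radial functions, $\partial_\varrho\Delta=\varrho^{-3}q(\varrho\partial_\varrho)$. Set
$$\gamma=\frac{4-d}3,\qquad k=\Big(\frac{d^2-2d+4}3\Big)^{1/2}.$$
Expanding gives
$$q(\gamma-k+k\xi)=k^3\xi(\xi-1)(\xi-2)+q(\gamma).$$
Put $z=\varrho^k$ and $u=\varrho^{\gamma-k}v(t,z)$. Then, in distributions on $\{\varrho>0\}$,
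$$\partial_\varrho\Delta u=k^3\varrho^{\gamma+2k-3}v_{zzz}+q(\gamma)\varrho^{-3}u.$$
The equation becomes $\omega v_t+J_z=0$, with
$$\omega=\varrho^{d-1+\gamma-k}\frac{d\varrho}{dz},\qquad J=\mathbf 1_P\,\varrho^{d-1}u^n\partial_\varrho\Delta u.$$
On compact ranges of $\varrho>0$, the function $u$ is bounded, and all powers of $\varrho$ are bounded above and away from zero. So $(v,J)$ satisfies (2). By Theorem 2, the support of $u(t,\cdot)$ in $\Omega\setminus\{0\}$ is constant. By continuity, its closure in $\Omega$ is the full support. ∎

**Corollary 9 (driven films).** *Let $u$ have the regularity and locally finite dissipation required in Theorem 1, and solve*
$$u_t+\big(\mathbf 1_Pu^n(u_{xxx}+g)\big)_x=0,$$
*where $u^{n/2}g\in L^2((0,T)\times I')$ for each compact $I'\subset I$. Then its support is constant.*

*Proof.* The flux satisfies (2), so Theorem 2 applies. ∎

For $u\in L^2(0,T;H^1_{\rm loc})$ this includes $g=\alpha-\beta u_x$ with constants $\alpha,\beta$, the usual model of gravity on an inclined plane. So a no-slip drop with finite dissipation cannot slide.

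The next statement covers the Navier-slip mobilities $s^3+\epsilon_ks^2$ and precursor films $u_0+\epsilon_k$, with $\epsilon_k\to0$.

**Corollary 10 (vanishing slip or precursor).** *Let $I$ be bounded. Let $m_k:[0,\infty)\to[0,\infty)$ be continuous, with $m_k(s)\to s^n$ locally uniformly. Let $0\le u_k\in C([0,T]\times\bar I)$ be weak solutions of $u_t+(m_k(u)u_{xxx})_x=0$, defined as in Section 1, with*
$$\sup_k\Big(\sup_t\|u_k(t)\|_{H^1(I)}+\iint_{\{u_k>0\}}m_k(u_k)(\partial_x^3u_k)^2\Big)<\infty.$$
*If $u_k(0,\cdot)\to u_0$ uniformly, then $u_k\to0$ uniformly on $[0,T]\times(I\setminus\operatorname{supp}u_0)$.*

*Proof.* The functions $g_k=\mathbf 1_{\{u_k>0\}}m_k(u_k)^{1/2}\partial_x^3u_k$ and the fluxes $m_k(u_k)^{1/2}g_k$ are bounded in $L^2$. Thus $\partial_tu_k$ is bounded in $L^2(0,T;H^{-1})$. A family bounded in $L^\infty(0,T;H^1(I))$ with time derivatives bounded in $L^2(0,T;H^{-1}(I))$ is relatively compact in $C([0,T]\times\bar I)$ [17, Corollary 4].

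Every subsequence therefore has a further subsequence along which $u_k\to u$ uniformly and $g_k\rightharpoonup g$ in $L^2$. The fluxes converge weakly to $u^{n/2}g$. On compact subsets of $P$ we have $\partial_x^3u_k\rightharpoonup u^{-n/2}g$, so $g=u^{n/2}u_{xxx}$ on $P$. Hence $u$ is a weak solution of (1) with finite dissipation and initial value $u_0$. By Theorem 1 it vanishes outside $\operatorname{supp}u_0$. ∎

Finally, stationary droplets are unique among solutions whose energy never exceeds its initial value. In [18] their uniqueness is proved under conditions on the profile near the contact points instead.

**Corollary 11.** *Let $u$ be as in Theorem 1, with initial value $u_0=A(x-\alpha)_+(\beta-x)_+$, where $A>0$ and $[\alpha,\beta]\subset I$. If $\int u_x(t,\cdot)^2\le\int(u_0')^2$ for all $t$, then $u(t,\cdot)=u_0$ for all $t$.*

*Proof.* By Theorem 1, $u(t,\cdot)$ is supported in $[\alpha,\beta]$. It therefore belongs to $H_0^1(\alpha,\beta)$ and has the same mass as $u_0$. Among such functions, $u_0$ is the unique minimizer of the Dirichlet energy. ∎

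In particular, for $n\ge3$ such a droplet keeps its nonzero contact angle forever. For $n<3$, by contrast, the same initial value gives rise to solutions with zero contact angle at almost every time [1, 6].
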